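# FINITELY GENERATED SIMPLE GROUPS IN WHICH ALL UNIMODULAR EQUATIONS ARE SOLVABLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every countable group embeds into a finitely generated simple group in which each unimodular equation, with arbitrary coefficients, has a solution. The simple groups can all be chosen among the quotients of one such group with twenty generators. The proof stores the solutions of all equations in a single unitary operator, which is itself a coefficient of these equations. A fixed point theorem over C\*-algebras resolves the circularity.

*Key words:* equations over groups, unimodular equations, simple groups, SQ-universality.

*MSC:* 20F70, 20E32, 20F05, 46L05.

## 1. Introduction

An equation $g_1x^{n_1}\dots g_kx^{n_k}=1$ with coefficients $g_i$ from a group $G$ is called *nonsingular* if $\sum n_i\ne0$ and *unimodular* if $\sum n_i=\pm1$. Following [KMO26], we call $G$ *unimodularly closed* if every unimodular equation over $G$ has a solution in $G$ itself. Compact connected Lie groups have this property [GR62], and so does Hall's universal locally finite group (see [KMO26]). Finitely generated examples are much scarcer. The classical ones come from the following fact.

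**Shmelkin theorem** [Sh67]. *Nilpotent groups are unimodularly closed.*

Among familiar finitely generated groups there are no others.

**Klyachko–Mikheenko–Olshanskii theorem** [KMO26]. *A finitely generated solvable or linear unimodularly closed group is nilpotent. Every finite quotient of a unimodularly closed group is nilpotent.*

However, nilpotency does not follow from finite generation alone.

**Osin's example** (see [KMO26]). *There is a two-generated unimodularly closed Golod–Shafarevich group.*

Osin solves each equation in a deep nilpotent quotient of a free group and then declares the approximate solution to be exact. So this construction also rests on nilpotency, and it cannot give a perfect group. These results leave two questions open, although [KMO26] does not state them. *Can a nontrivial finitely generated unimodularly closed group be perfect, or even simple? Which groups embed into finitely generated unimodularly closed groups?* We answer both.

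For equations of the form $v(x_1,\dots,x_n)=g$, where $v$ contains no coefficients, finitely generated closed groups have been constructed by small cancellation ([Gu86], [MO98]). Our equations have arbitrary coefficients, and the method is different. It also applies to some systems. Following Levine [Le89], we call a system
$$x_j=w_j(x_1,\dots,x_n),\qquad j=1,\dots,n,\qquad w_j\in G*F(x_1,\dots,x_n),$$
*contractible* if each $w_j$ lies in the normal closure of $G$. This means that erasing the coefficients turns $w_j$ into a word freely equal to 1. An equation $w=1$ with exponent sum $\varepsilon=\pm1$ is equivalent to the contractible equation $x=xw^{-\varepsilon}$.

**Theorem 1.** *There is a group $\Gamma$ with twenty generators such that*

1) *every contractible system over $\Gamma$ has a solution in $\Gamma$;*
2) *every countable group embeds into a simple quotient of $\Gamma$.*

Property 1) passes to quotients. Also, there are continuum many finitely generated groups, and a countable group contains only countably many of them. This gives the following.

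**Corollary.** *Every countable group embeds into a finitely generated simple unimodularly closed group. In particular, there are continuum many such simple groups.*

**Remark 1.** The corollary implies the Kervaire–Laudenbach conjecture, which says that a unimodular equation over any group is solvable in an overgroup. The conjecture was proved for finite groups in [GR62] and for torsion-free groups in [Kl93]. Proofs in full generality have recently been announced in [OAI26a] and [OAI26b]. We use none of these results, and they do not suffice for our purpose. Adjoining solutions one by one gives an infinitely generated closed group, and embedding it into a finitely generated group creates new equations.

**Remark 2.** Some restriction on the systems is necessary, since existentially closed groups are never finitely generated (see [LS77]). We do not know whether a nontrivial finitely generated group can contain solutions of all *nonsingular* equations over it. Our proof does not settle this.

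The group $\Gamma$ is defined by an explicit scheme of relations, and the work lies in showing that they do not collapse it. We do this using unitary groups of C\*-algebras. For a unital C\*-algebra $A$, let $A\langle x\rangle$ be the universal unital C\*-algebra generated by $A$ and a Hermitian contraction $x$, that is, the full unital free product of $A$ and $C[-1,1]$. Our first tool is a version of Brouwer's theorem.

**Theorem 2.** *Let $A$ be a nonzero unital C\*-algebra and let $\varphi\in A\langle x\rangle$ be a Hermitian contraction. Then the closed ideal generated by $x-\varphi$ is proper.*

To state the second tool, let $\mathcal B$ be the algebra of all bounded operators on a separable infinite-dimensional Hilbert space. A *$\mathcal B$-algebra* is a unital C\*-algebra $D$ with a unital \*-homomorphism $\mathcal B\to D$. We denote elements of $\mathcal B$ and their images in $D$ by the same letters. Call a pair of isometries $u,v\in\mathcal B$ *admissible* if their ranges are orthogonal and the sum of these ranges has infinite codimension. For such a pair and $h\in D$, put
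$$\delta_{u,v}(h)=uhu^*-vhv^*.$$

**Proposition 1.** *There are admissible pairs $(u_l,v_l)$, $l=1,\dots,15$, with the following property. Put $\delta_l=\delta_{u_l,v_l}$. In any $\mathcal B$-algebra $D$, each element of the identity component of the unitary group is a finite product of elements $\exp(i\delta_l(h))$, where the $h\in D$ are Hermitian contractions.*

Several ideas below are borrowed.

- Encoding a sequence of elements in one generator goes back to [NN59]; see also [Ga95].
- The Neumann series in Section 3 is an argument from [Po02].
- Lemma 3 is an operator form of the scaling certificates of robust control ([FTD91], [MT93]).
- In Section 5 we mix the copies of a relation by a scalar matrix found by a finite-dimensional topological argument. As far as we recall, this idea comes from [OAI26a].

**Notation.** Inner products are linear in the first argument. The unitary group of $D$ is denoted by $U(D)$. Its identity component $U_0(D)$ is a normal subgroup. For a complex square matrix $Z$, we put $\operatorname{Re}Z=(Z+Z^*)/2$ and call $Z$ *accretive* if $\operatorname{Re}Z\ge0$. Scalar matrices act on tuples of vectors in the usual way.

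## 2. Proof of Theorem 1

Choose isometries $s_n\in\mathcal B$, $n\in\mathbb Z$, whose ranges form an orthogonal decomposition of the Hilbert space. Let $\tau$ be the unitary with $\tau s_n=s_{n+1}$ for all $n$. For $m\ne n$, let $\sigma_{m,n}$ be the unitary with
$$\sigma_{m,n}s_m=s_n,\qquad \sigma_{m,n}s_n=s_m,\qquad \sigma_{m,n}s_r=s_r\quad(r\ne m,n).$$
Put $\sigma=\sigma_{0,1}$. The group $\langle\sigma,\tau\rangle$ contains all transpositions $\sigma_{m,n}$, and they are conjugate to $\sigma$ in it. Since the pairs from Proposition 1 are admissible, there are unitaries $\kappa_l\in\mathcal B$ with $\kappa_ls_0=u_l$ and $\kappa_ls_{-1}=v_l$.

Let $F$ be the free group with basis
$$\mathcal G=\{a,b,c,f,t,k_1,\dots,k_{15}\}.$$
Fix conjugates $c_{m,n}$ of $c$ in $\langle c,t\rangle$ that turn into $\sigma_{m,n}$ under the substitution $c\mapsto\sigma$, $t\mapsto\tau$. For $m\ge1$, put
$$e_{l,m}=k_l\cdot c_{m,0}\,f\,c_{m,0}\cdot c_{m,-1}\,f^{-1}c_{m,-1}\cdot k_l^{-1}.$$
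These words lie in the normal closure of $c$. They retrieve the data stored in $f$.

**Lemma 1.** *Let $D$ be a $\mathcal B$-algebra, let $I$ be a finite set of positive integers, and let $h_m\in D$, $m\in I$, be Hermitian. Suppose that a homomorphism $\theta\colon F\to U(D)$ satisfies*
$$\theta(c)=\sigma,\quad\theta(t)=\tau,\quad\theta(k_l)=\kappa_l,\quad\theta(f)=\exp\Big(i\sum_{m\in I}s_mh_ms_m^*\Big).\tag{1}$$
*Then $\theta(e_{l,m})=\exp(i\delta_l(h_m))$ for all $l$ and all $m\in I$.*

**Proof.** Put $h'=\sum_{r\in I\setminus\{m\}}s_rh_rs_r^*$. The two middle factors of $e_{l,m}$ are mapped to
$$\exp\big(i(h'+s_0h_ms_0^*)\big)\quad\text{and}\quad\exp\big(-i(h'+s_{-1}h_ms_{-1}^*)\big).$$
The elements $h'$, $s_0h_ms_0^*$ and $s_{-1}h_ms_{-1}^*$ commute, because their pairwise products vanish. So the product of the two factors is $\exp(i\delta_{s_0,s_{-1}}(h_m))$. Conjugating it by $\kappa_l$ gives the assertion. ∎

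**The definition of $\Gamma$.** Let $\mathcal U_n$ be the universal unital C\*-algebra generated by $\mathcal B$, Hermitian contractions $y_g$ ($g\in\mathcal G$), and unitaries $x_1,\dots,x_n$. Consider the homomorphism
$$F*F(x_1,\dots,x_n)\to U(\mathcal U_n),\qquad g\mapsto\exp(i\pi y_g),\quad x_j\mapsto x_j.$$
It maps $F$, and hence the normal closure of $F$, into $U_0(\mathcal U_n)$.

Let $\Sigma=\{x_j=w_j\mid j=1,\dots,n\}$ be a contractible system over $F$. By Proposition 1, the image $\bar w_j$ of $w_j$ in $\mathcal U_n$ has a factorisation
$$\bar w_j=\prod_{m\in I(\Sigma,j)}\exp\big(i\delta_{l(m)}(\varphi_m)\big),\tag{2}$$
where the $\varphi_m\in\mathcal U_n$ are Hermitian contractions. Here the factors are numbered, in increasing order, by a finite set $I(\Sigma,j)$ of positive integers.

There are only countably many contractible systems over $F$. So we can fix factorisations (2) for all of them in such a way that the sets $I(\Sigma,j)$ are pairwise disjoint. Put
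$$\hat x_{\Sigma,j}=\prod_{m\in I(\Sigma,j)}e_{l(m),m}\in F.$$
Let $\Gamma$ be the quotient of $F$ by the relations
$$\hat x_{\Sigma,j}=w_j(\hat x_{\Sigma,1},\dots,\hat x_{\Sigma,n})\tag{3}$$
for all $\Sigma$ and $j$.

Any contractible system over $\Gamma$ lifts to a contractible system over $F$, so assertion 1) holds by construction. Moreover, for each $g\in F$, the system $\Sigma=\{x_1=g\}$ is contractible and gives the relation $g=\hat x_{\Sigma,1}$. Therefore

$$\Gamma\text{ is the normal closure of }c.\tag{4}$$

**Lemma 2.** *Let $\alpha,\beta\in\mathcal B$ be unitaries and let $\mathcal S$ be a finite set of contractible systems over $F$. Then there are a nonzero $\mathcal B$-algebra $D$ and a homomorphism $F\to U(D)$ that sends $a,b,c$ to $\alpha,\beta,\sigma$ and respects relations* (3) *for all $\Sigma\in\mathcal S$.*

**Proof.** Let $I$ be the union of the sets $I(\Sigma,j)$ with $\Sigma\in\mathcal S$. In the algebra $\mathcal B\langle x\rangle$, put $h_m=s_m^*xs_m$ for $m\in I$. Define $\theta\colon F\to U(\mathcal B\langle x\rangle)$ by (1) together with $\theta(a)=\alpha$ and $\theta(b)=\beta$.

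For each $g\in\mathcal G$, choose a Hermitian contraction $\tilde y_g\in\mathcal B\langle x\rangle$ with $\theta(g)=\exp(i\pi\tilde y_g)$. For $g=f$, take $\pi^{-1}\sum s_mh_ms_m^*$. The images of the other generators lie in $\mathcal B$, where the Borel functional calculus provides such logarithms.

For each $\Sigma\in\mathcal S$ with $n$ unknowns, the universal property gives a \*-homomorphism
$$\Theta_\Sigma\colon\mathcal U_n\to\mathcal B\langle x\rangle,\qquad y_g\mapsto\tilde y_g,\quad x_j\mapsto\theta(\hat x_{\Sigma,j}),$$
which is the identity on $\mathcal B$. For $m\in I(\Sigma,j)$, put $\psi_m=\Theta_\Sigma(\varphi_m)$. Applying $\Theta_\Sigma$ to (2), and using Lemma 1 for the second equality, we obtain
$$\theta\big(w_j(\hat x_{\Sigma,1},\dots,\hat x_{\Sigma,n})\big)=\prod_{m\in I(\Sigma,j)}\exp\big(i\delta_{l(m)}(\psi_m)\big),$$
$$\theta(\hat x_{\Sigma,j})=\prod_{m\in I(\Sigma,j)}\exp\big(i\delta_{l(m)}(h_m)\big).$$

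The element $\varphi=\sum_{m\in I}s_m\psi_ms_m^*$ is a Hermitian contraction, because the isometries $s_m$ have orthogonal ranges. By Theorem 2, the quotient $D$ of $\mathcal B\langle x\rangle$ by the closed ideal generated by $x-\varphi$ is nonzero. In $D$ we have
$$h_m=s_m^*\varphi s_m=\psi_m\qquad(m\in I).$$
So the two products above coincide in $D$. ∎

Now we prove assertion 2). Let $S$ be a countable group. By the standard embedding theorems [LS77, Section IV.3], there are inclusions
$$S\times\mathbb Z\times\mathbb Z_2\subseteq T\subseteq T^+,$$
where $T$ is countable and simple, and $T^+$ is generated by two elements $a_0,b_0$. Take an involution in $T$ and write it as a word $c_0(a_0,b_0)$.

In the regular representation of $T^+$, both eigenspaces of this involution are infinite-dimensional. The same is true of $\sigma$. Hence there is a homomorphism $T^+\to U(\mathcal B)$ sending $c_0(a_0,b_0)$ to $\sigma$. Let $\alpha$ and $\beta$ be the images of $a_0$ and $b_0$.

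Let $E$ be the quotient of $\Gamma$ obtained by imposing $c=c_0(a,b)$ and by imposing on $a,b$ all relations that hold between $a_0,b_0$. We claim that $c\ne1$ in $E$. Otherwise the equality $c=1$ follows from these additional relations and finitely many relations (3). Lemma 2 then gives a nonzero $\mathcal B$-algebra in which $\sigma=1$. But in such an algebra $s_0=\sigma s_0=s_1$, and so $1=s_0^*s_1=0$. This proves the claim.

The nontrivial finitely generated group $E$ has a simple quotient $\bar E$. By (4), the image of $c$ in $\bar E$ is nontrivial. So the natural homomorphism $T\to\bar E$ is nontrivial. It is injective, since $T$ is simple. Thus $S$ embeds into $\bar E$, and Theorem 1 is proved.

## 3. Proof of Proposition 1

Take isometries $r_1,r_2,r_3\in\mathcal B$ with $r_1r_1^*+r_2r_2^*+r_3r_3^*=1$. Our fifteen pairs are
$$\Big(\frac{r_j+r_k}{\sqrt2},\frac{r_j-r_k}{\sqrt2}\Big),\qquad\Big(\frac{r_j-ir_k}{\sqrt2},\frac{r_j+ir_k}{\sqrt2}\Big)\qquad(1\le j<k\le3)$$
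and
$$(r_j,r_{j+1}),\qquad(r_{j+1},r_jr_1),\qquad(r_{j+1},r_jr_2)\qquad(j=1,2,3),$$
with indices taken modulo 3. Each pair consists of isometries with orthogonal ranges, and both ranges are orthogonal to the range of one of $r_1,r_2,r_3$. So all these pairs are admissible.

Let $D_{\rm h}$ be the real Banach space of Hermitian elements of $D$. We first show that
$$D_{\rm h}=\sum_{l=1}^{15}\delta_l(D_{\rm h}).\tag{5}$$
An element $h\in D_{\rm h}$ equals $\sum r_jh_{jk}r_k^*$, where $h_{jk}=r_j^*hr_k$.

For $j<k$, write $h_{jk}=p+iq$ with $p,q\in D_{\rm h}$. Then
$$r_jh_{jk}r_k^*+r_kh_{kj}r_j^*=(r_jpr_k^*+r_kpr_j^*)+i(r_jqr_k^*-r_kqr_j^*).$$
The two summands on the right are the values at $p$ and at $q$ of the maps $\delta$ given by the two pairs with indices $j,k$.

For the diagonal terms, consider the operator $\Psi(y)=\frac12(r_1yr_1^*+r_2yr_2^*)$ on $D_{\rm h}$. Its norm is at most $\frac12$. Therefore $h_{jj}=y-\Psi(y)$ with $y=\sum_{n\ge0}\Psi^n(h_{jj})$, and
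$$r_jh_{jj}r_j^*=\delta_{r_j,r_{j+1}}(y)+\delta_{r_{j+1},r_jr_1}(y/2)+\delta_{r_{j+1},r_jr_2}(y/2).$$
This proves (5).

We use Graves' theorem [Gr50]: *a $C^1$ map between Banach spaces whose derivative at a point is surjective sends neighbourhoods of this point onto neighbourhoods of its image.* The map
$$(h_1,\dots,h_{15})\mapsto-i\log\prod_{l=1}^{15}\exp(i\delta_l(h_l))$$
is smooth near $0\in D_{\rm h}^{15}$ and takes values in $D_{\rm h}$. Its derivative at $0$ is $\sum\delta_l(h_l)$, which is surjective by (5).

The finite products described in Proposition 1 form a subgroup of $U(D)$. We have just seen that this subgroup contains a neighbourhood of 1. So it is open and closed, and it contains $U_0(D)$. ∎

## 4. Programs and multipliers

Fix a nonzero unital C\*-algebra $A$. By a *module* we mean a Hilbert space $H$ with a unital \*-representation of $A$. A representation of $A\langle x\rangle$ is the same thing as a module together with a Hermitian contraction $X$ on it. A *polynomial* is a finite sum of monomials $a_nx\dots a_1xa_0$ with $a_s\in A$. The polynomials form a dense \*-subalgebra of $A\langle x\rangle$.

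A *linear expression* is an $A$-linear combination of variables, which will take values in a module. A *program* with input $\xi$ and *slots* $1,\dots,m$ is a list of linear expressions
$$v_s=\alpha_s\xi+\sum_{r<s}\alpha_{sr}y_r,\qquad s=1,\dots,m.$$
Each tuple $(\xi,y)\in H\times H^m$ thus determines $v\in H^m$. We always put
$$p=v+y,\qquad q=v-y.$$

A tuple is a *run* if there is a Hermitian contraction $X$ on $H$ with $y_s=Xv_s$ for all $s$. Given $X$ and $\xi$, there is exactly one such run. In particular, a nonzero run has $\xi\ne0$. For any finite set of polynomials $b_i$, there are a program and linear expressions in $\xi,y$ that take the values $b_i(X)\xi$ on runs. It suffices to use one slot for each occurrence of $x$.

For a complex $m\times m$ matrix $Z$, put
$$[Z]=\operatorname{Re}\langle Zp,q\rangle.$$
This is a real quadratic function of the tuple $(\xi,y)$.

**Lemma 3.** *Let $Q(\xi,y)$ be a real linear combination of squared norms of linear expressions. Suppose that $Q>0$ on all nonzero runs in all modules. Then there are a matrix $Z$ with $\operatorname{Re}Z>0$ and a number $\varepsilon>0$ such that*
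$$Q\ge[Z]+\varepsilon(\|\xi\|^2+\|y\|^2)$$
*for all tuples in all modules.*

**Proof.** To each tuple assign the matrix $\Delta$ with entries $\Delta_{rs}=\langle p_r,q_s\rangle$. Then $[Z]=\operatorname{Re}\operatorname{tr}(Z\Delta)$. We claim that a tuple is a run if and only if $\Delta$ is positive semidefinite.

On a run, $\Delta_{rs}=\langle(1-X^2)v_r,v_s\rangle$, so $\Delta\ge0$. For the converse, write
$$\Delta_{rs}=\big(\langle v_r,v_s\rangle-\langle y_r,y_s\rangle\big)+\big(\langle y_r,v_s\rangle-\langle v_r,y_s\rangle\big).$$
The two brackets are the Hermitian and skew-Hermitian parts of $\Delta$. If $\Delta\ge0$, then the first part is positive semidefinite and the second vanishes. So $v_s\mapsto y_s$ defines a symmetric contraction from the linear span of the $v_s$ to $H$. By Krein's theorem [Kr47], *a symmetric contraction defined on a subspace of a Hilbert space extends to a Hermitian contraction of the whole space.* The claim follows.

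Let $C\subset\mathbb R\times M_m(\mathbb C)$ be the set of pairs $(Q,\Delta)$ arising from tuples of norm one in all modules. The number $Q$ and the entries of $\Delta$ are the values, at fixed elements of $M_{m+1}(A)$, of the vector state given by $(\xi,y)\in H^{m+1}$. By the GNS construction, every state of $M_{m+1}(A)$ arises in this way. So $C$ is the image of the state space under a weak\*-continuous affine map. Hence $C$ is compact and convex.

By the claim and the hypothesis, $C$ does not meet the closed cone $\{Q\le0,\ \Delta\ge0\}$. Therefore some real linear functional
$$\lambda Q-\operatorname{Re}\operatorname{tr}(Z\Delta)$$
is nonpositive on this cone and has a positive minimum on $C$. The first property means that $\lambda\ge0$ and $Z$ is accretive. Evaluating the functional on a run of norm one shows that $\lambda\ne0$. So we may assume that $\lambda=1$.

Since $C$ is bounded, the minimum stays positive if we add a small positive multiple of the identity matrix to $Z$. The required inequality now follows by homogeneity. ∎

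**Lemma 4.** *Let $\varphi$ be a Hermitian polynomial with $\|\varphi\|<1$. Then there are a program with input $\eta$, a linear expression $z$ equal to $\varphi(X)\eta$ on runs, an accretive matrix $P$, and a Hermitian matrix $J$ such that, for all tuples in all modules,*
$$\operatorname{Re}\langle\eta+z,\eta-z\rangle\ge\operatorname{Re}\langle Pp,q\rangle,\qquad\operatorname{Im}\langle\eta+z,\eta-z\rangle=\operatorname{Im}\langle Jp,q\rangle.\tag{6}$$

**Proof.** Write $\varphi$ as a sum of terms $\omega+\omega^*$, where $\omega=a_nx\dots a_1xa_0$ is a monomial. For each term with $n\ge1$, introduce slots $1,\dots,n,n',\dots,1'$, in this order. Marking the data of the last $n$ slots by primes, put
$$v_1=a_0\eta,\qquad v_{s+1}=a_sy_s,\qquad v'_n=a_n^*\eta,\qquad v'_s=a_s^*y'_{s+1}\qquad(1\le s<n),$$
and $z_\omega=a_ny_n+a_0^*y_1'$. For a term with $n=0$, put $z_\omega=(a_0+a_0^*)\eta$. The expression $z=\sum z_\omega$ equals $\varphi(X)\eta$ on runs.

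Since $\langle y_s,v_s'\rangle=\langle v_{s+1},y'_{s+1}\rangle$ for $s<n$, the following sum telescopes:
$$\sum_{s=1}^n\big(\langle y_s,v'_s\rangle-\langle v_s,y'_s\rangle\big)=\langle a_ny_n,\eta\rangle-\langle\eta,a_0^*y_1'\rangle.$$
The imaginary part of the right-hand side is $\operatorname{Im}\langle z_\omega,\eta\rangle$. On the other hand,
$$\operatorname{Im}\big(\langle p_s,q'_s\rangle+\langle p'_s,q_s\rangle\big)=2\operatorname{Im}\big(\langle y_s,v'_s\rangle-\langle v_s,y'_s\rangle\big).$$
The terms with $n=0$ contribute nothing to $\operatorname{Im}\langle z,\eta\rangle$.

Let $J$ be the permutation matrix that interchanges each slot $s$ with the corresponding slot $s'$. Then
$$\operatorname{Im}\langle Jp,q\rangle=2\operatorname{Im}\langle z,\eta\rangle=\operatorname{Im}\langle\eta+z,\eta-z\rangle.$$

Finally, $\operatorname{Re}\langle\eta+z,\eta-z\rangle=\|\eta\|^2-\|z\|^2$ is positive on nonzero runs, because $\|\varphi\|<1$. Lemma 3 provides the matrix $P$. ∎

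Now take $d$ copies of this program, with inputs $\eta=(\eta_1,\dots,\eta_d)$ and outputs $z=(z_1,\dots,z_d)$. Let $p$ and $q$ refer to the slots of all the copies. For an accretive $d\times d$ matrix $T=K+iG$, where $K\ge0$ and $G=G^*$, put
$$T^\sharp=K\otimes P+iG\otimes J.$$
The matrix $T^\sharp$ is accretive, since $\operatorname{Re}T^\sharp=K\otimes\operatorname{Re}P$.

**Lemma 5.** *For all tuples, $\operatorname{Re}\langle T(\eta+z),\eta-z\rangle\ge\operatorname{Re}\langle T^\sharp p,q\rangle$.*

**Proof.** Both sides are real-linear in $T$. By the spectral theorem, it suffices to consider $T=ee^*$ and $T=\pm i\,ee^*$, where $e\in\mathbb C^d$. Form the linear combination of the $d$ tuples with coefficients $\bar e_1,\dots,\bar e_d$. It is a tuple for one copy of the program. Applied to this tuple, the first part of (6) settles the case $T=ee^*$, and the second part gives equality for $T=\pm i\,ee^*$. ∎

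## 5. Proof of Theorem 2

Suppose that the closed ideal generated by $x-\varphi$ is the whole algebra. Then the algebraic ideal is dense and contains an invertible element. So
$$\sum_{i=1}^da_i(x-\varphi)b_i=1$$
for some $a_i,b_i\in A\langle x\rangle$. This sum remains invertible under small perturbations of $\varphi$ and the $b_i$. We may therefore assume that the $b_i$ are polynomials, that $\varphi$ is a Hermitian polynomial with $\|\varphi\|<1$, and that
$$\sum_{i=1}^d\big\|(X-\varphi(X))\,b_i(X)\xi\big\|^2>0\tag{7}$$
for every module, every Hermitian contraction $X$ on it, and every vector $\xi\ne0$.

**A negative form.** Build a program with input $\xi$ from three consecutive parts:

a) a program with linear expressions $\eta_1,\dots,\eta_d$ that equal $b_1(X)\xi,\dots,b_d(X)\xi$ on runs;

b) $d$ copies of the program from Lemma 4, with inputs $\eta_i$ and outputs $z_i$;

c) $d$ further slots, whose expressions $v$ are $\eta_1,\dots,\eta_d$.

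Let $R$ be the total number of slots in parts a) and b). Write a tuple as $(\xi,y,y_0)$, where $y\in H^R$ corresponds to a) and b), and $y_0\in H^d$ corresponds to c). In block notation, the index 0 refers to part c) and the index 1 to the other slots. We regard $T^\sharp$ as an $R\times R$ matrix, extending it by zeros on part a).

By (7), the form $Q=\|y_0-z\|^2$ is positive on nonzero runs. Let $Z$ and $\varepsilon\le1$ be given by Lemma 3.

*From now on we consider only tuples with $y_0=z$.* Thus
$$p_0=\eta+z,\qquad q_0=\eta-z,$$
and all components of $p=(p_0,p_1)$ and $q=(q_0,q_1)$ are linear expressions in the free variables $\xi$ and $y$. On these tuples $Q=0$, so
$$[Z]\le-\varepsilon(\|\xi\|^2+\|y\|^2).\tag{8}$$
Lemma 5 says that, for every accretive $T$,
$$\operatorname{Re}\langle Tp_0,q_0\rangle\ge\operatorname{Re}\langle T^\sharp p_1,q_1\rangle.\tag{9}$$

**A deformation.** There is a constant $C_0$ such that $\|v_s\|^2\le C_0\sum_{r<s}\|y_r\|^2$ for all $s\le R$ whenever $\xi=0$. By downward induction, choose numbers $\lambda_R,\dots,\lambda_1$ with
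$$\lambda_r\ge1+C_0\sum_{s>r}\lambda_s.$$
Put $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_R)$. For $\xi=0$, we have
$$[0\oplus\Lambda]=\sum_s\lambda_s(\|v_s\|^2-\|y_s\|^2)\le-\|y\|^2.$$

For $\nu\in[0,1]$, put $Z^\nu=(1-\nu)Z+\nu(0\oplus\Lambda)$. These matrices are accretive, and $\operatorname{Re}Z^\nu_{11}\ge\mu$ for some $\mu>0$ independent of $\nu$. Also,
$$[Z^\nu]\le-\varepsilon\|y\|^2\qquad\text{if }\xi=0.\tag{10}$$

**The choice of $T$.** For an accretive $d\times d$ matrix $T$, put
$$W=Z^\nu_{11}+T^\sharp,\qquad\Phi_\nu(T)=Z^\nu_{00}-Z^\nu_{01}W^{-1}Z^\nu_{10}.$$
Since $\operatorname{Re}W\ge\mu$, the matrix $W$ is invertible and $\|W^{-1}\|\le1/\mu$. So $\|\Phi_\nu(T)\|\le\rho$ for a constant $\rho$ independent of $\nu$ and $T$.

The matrix $\Phi_\nu(T)$ is accretive. Indeed, for $e\in\mathbb C^d$ and $\tilde e=(e,-W^{-1}Z^\nu_{10}e)$, we have
$$\langle\Phi_\nu(T)e,e\rangle=\big\langle\big(Z^\nu+(0\oplus T^\sharp)\big)\tilde e,\tilde e\big\rangle.$$
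Thus $\Phi_\nu$ is a continuous family of self-maps of the compact convex set $\mathcal K$ of accretive matrices of norm at most $\rho$. Note that $\Phi_1$ is identically zero.

We use Browder's theorem [Br60]: *if $\mathcal K$ is a nonempty compact convex subset of a finite-dimensional space and $\Phi\colon[0,1]\times\mathcal K\to\mathcal K$ is continuous, then the set $\{(\nu,T)\mid\Phi_\nu(T)=T\}$ has a connected subset that meets both $\nu=0$ and $\nu=1$.* Let $\mathcal C$ be such a subset. It contains the point $(1,0)$.

For $(\nu,T)\in\mathcal C$, consider the matrix
$$M=Z^\nu-(T\oplus0)+(0\oplus T^\sharp).$$
Inequality (9) gives
$$[M]\le[Z^\nu].\tag{11}$$
The equality $T=\Phi_\nu(T)$ means that $M$ factorises:
$$M=\begin{pmatrix}Z^\nu_{01}W^{-1}Z^\nu_{10}&Z^\nu_{01}\\Z^\nu_{10}&W\end{pmatrix}=\begin{pmatrix}Z^\nu_{01}W^{-1}\\1\end{pmatrix}\begin{pmatrix}Z^\nu_{10}&W\end{pmatrix}.$$

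Fix a nonzero module $H$ and define the bounded linear operator
$$N_{\nu,T}\colon H\times H^R\to H^R,\qquad N_{\nu,T}(\xi,y)=Z^\nu_{10}p_0+Wp_1.$$
The factorisation of $M$ shows that
$$|[M]|\le C_1\|N_{\nu,T}(\xi,y)\|\cdot\|(\xi,y)\|,\tag{12}$$
where the constant $C_1>0$ does not depend on $(\nu,T)\in\mathcal C$.

**The contradiction.** Consider the operators $L_{\nu,T}\colon y\mapsto N_{\nu,T}(0,y)$ on $H^R$. They depend norm-continuously on $(\nu,T)$. By (10), (11) and (12), they are uniformly bounded below:
$$\|L_{\nu,T}\,y\|\ge\frac{\varepsilon}{C_1}\|y\|\qquad\text{for all }(\nu,T)\in\mathcal C.$$

The points of $\mathcal C$ at which $L_{\nu,T}$ is invertible form an open subset of $\mathcal C$. This subset is also closed, since the inverses have uniformly bounded norms. It contains $(1,0)$, because $L_{1,0}\,y=\Lambda(y+v)$ and the map $y\mapsto v$ is strictly triangular. As $\mathcal C$ is connected, $L_{\nu,T}$ is invertible everywhere on $\mathcal C$.

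Take a point $(0,T)\in\mathcal C$ and a nonzero vector $\xi\in H$. Since $L_{0,T}$ is surjective, there is $y\in H^R$ with $N_{0,T}(\xi,y)=0$. For this tuple, (12), (11) and (8) give
$$0=[M]\le[Z]\le-\varepsilon\|\xi\|^2<0.$$
This contradiction proves Theorem 2. ∎

## REFERENCES

[Br60] Browder F.E. On continuity of fixed points under deformations of continuous mappings // Summa Brasil. Math. 1960. V.4. P.183–191.

[FTD91] Fan M.K.H., Tits A.L., Doyle J.C. Robustness in the presence of mixed parametric uncertainty and unmodeled dynamics // IEEE Trans. Automat. Control. 1991. V.36. P.25–38.

[Ga95] Galvin F. Generating countable sets of permutations // J. London Math. Soc. 1995. V.51. P.230–242.

[GR62] Gerstenhaber M., Rothaus O.S. The solution of sets of equations in groups // Proc. Nat. Acad. Sci. USA. 1962. V.48. P.1531–1533.

[Gr50] Graves L.M. Some mapping theorems // Duke Math. J. 1950. V.17. P.111–114.

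[Gu86] Guba V.S. A finitely generated complete group // Izv. Akad. Nauk SSSR Ser. Mat. 1986. V.50. P.883–924.

[Kl93] Klyachko A.A. A funny property of sphere and equations over groups // Comm. Algebra. 1993. V.21. P.2555–2575.

[KMO26] Klyachko A.A., Mikheenko M.A., Olshanskii A.Yu. Solvability of unimodular equations in groups and Lie algebras // arXiv:2608.28045.

[Kr47] Krein M.G. The theory of self-adjoint extensions of semi-bounded Hermitian transformations and its applications. I // Mat. Sbornik. 1947. V.20. P.431–495.

[Le89] Levine J.P. Link concordance and algebraic closure. II // Invent. Math. 1989. V.96. P.571–592.

[LS77] Lyndon R.C., Schupp P.E. Combinatorial Group Theory. Springer-Verlag, 1977.

[MT93] Megretski A., Treil S. Power distribution inequalities in optimization and robustness of uncertain systems // J. Math. Systems Estim. Control. 1993. V.3. P.301–319.

[MO98] Mikhajlovskii K.V., Olshanskii A.Yu. Some constructions relating to hyperbolic groups // London Math. Soc. Lecture Note Ser. 1998. V.252. P.263–290.

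[NN59] Neumann B.H., Neumann H. Embedding theorems for groups // J. London Math. Soc. 1959. V.34. P.465–479.

[OAI26a] OpenAI. The Kervaire theorem for groups. Preprint, September 2026.

[OAI26b] OpenAI. Nonsingular systems of equations over arbitrary groups. Preprint, October 2026.

[Po02] Pop C. Finite sums of commutators // Proc. Amer. Math. Soc. 2002. V.130. P.3039–3041.

[Sh67] Shmel'kin A.L. Complete nilpotent groups // Algebra i Logika. 1967. V.6. no.2. P.111–114.
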